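\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Pu's inequality and the filling area conjecture]{Tame measures, Pu's inequality in all dimensions, and the filling area conjecture}
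\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, the round metric on $\R P^n$ has the least volume among all Riemannian metrics with the same systole. The same sharp inequality holds for every closed $n$-manifold carrying a class $w\in H^1(M^n;\Z_2)$ with $w^n\neq 0$. It follows that the hemisphere has the least volume among all fillings of the round sphere, whatever their topology. In dimension two this is Gromov's filling area conjecture. We also show that the best constant in Gromov's systolic inequality for essential $n$-manifolds is $\sqrt{\pi n/(2e)}+O(1)$, so that round projective spaces are asymptotically extremal among all essential manifolds.

These results follow from a theorem about probability measures on $M^n$. We call a measure tame if it satisfies an inequality between mutual information and Fisher information that holds for a Gaussian measure of entropy $\log\vol(M^n)$. Using Morse theory, we show that the fundamental class of $M^n$ bounds in every neighborhood of the set of tame measures.
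\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results: sharp systolic and filling inequalities}

All manifolds below are smooth and connected. We write $|S^n|$ for the volume of the unit sphere $S^n\subset\R^{n+1}$.

\begin{definition*}
Let $M^n$ be a closed Riemannian manifold. Its \emph{systole} $\sys_1(M^n)$ is the least length of a non-contractible loop. For a non-zero class $w\in H^1(M^n;\Z_2)$ we denote by $\sys_w(M^n)$ the least length of a loop on which $w$ does not vanish. Thus $\sys_1\le\sys_w$.
\end{definition*}

\begin{theorem}\label{pu}
Let $M^n$ be a closed Riemannian manifold, and let $w\in H^1(M^n;\Z_2)$ satisfy $w^n\ne0$. Then
$$\vol(M^n)\ \ge\ \frac{|S^n|}{2}\left(\frac{\sys_w(M^n)}{\pi}\right)^n.$$
In particular, the round metric maximizes $\sys_1^n/\vol$ among all Riemannian metrics on $\R P^n$.
\end{theorem}

\begin{theorem}\label{fill}
Let $W^n$, $n\ge2$, be a compact Riemannian manifold, orientable or not, with $\partial W^n=S^{n-1}$. Assume that $\dist_{W}(x,y)\ge\dist_{S^{n-1}}(x,y)$ for all $x,y\in S^{n-1}$, where $\dist_{S^{n-1}}$ is the intrinsic distance of the unit sphere. Then
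$$\vol(W^n)\ \ge\ \tfrac12|S^n|.$$
In particular, every surface that fills a circle of length $2\pi$ isometrically has area at least $2\pi$.
\end{theorem}

The round projective space gives equality in Theorem \ref{pu}, and the hemisphere gives equality in Theorem \ref{fill}. We do not determine whether there are other cases of equality.

\subsection{Pu's inequality and the filling area conjecture}

Pu ([Pu]) proved Theorem \ref{pu} for $\R P^2$. His argument uses the uniformization theorem, and in higher dimensions it applies only to metrics conformal to the round one.

Gromov ([G]) deduced from Pu's inequality that Theorem \ref{fill} holds when $W$ is a two-dimensional disc, and conjectured it for all orientable surfaces. This is the \emph{filling area conjecture}. The corresponding question for round spheres of higher dimension also goes back to [G]. Bangert, Croke, Ivanov and Katz ([BCIK]) settled the case of genus one. Ivanov ([I]) treated Finsler discs, and Cossarini ([C]) treated M\"obius bands. For orientable surfaces of arbitrary genus Z\"ust ([Z]) obtained the lower bound $\pi^2/2$. Chen, Li and Zhong ([CLZ]) recently raised it to $5.40$, and proved the bound $14\zeta(3)/\pi\approx5.36$ without orientability. In higher dimensions, sharp filling inequalities are known for domains in Euclidean space and for nearly flat metrics ([G], [BI]).

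For $n=2$, Theorem \ref{pu} also contains the relative version of Pu's inequality, which was proved in [BCIK] for hyperelliptic surfaces. Let $X$ be a closed orientable surface of even genus with a free orientation-reversing isometric involution $\tau$. The surface $X/\tau$ has odd Euler characteristic, so $w_1^2\neq0$. Therefore $\dist(x,\tau x)^2\le\frac{\pi}{4}\operatorname{area}(X)$ for some $x\in X$.

\subsection{Essential manifolds and the optimal systolic constant}

Throughout the paper, the fundamental class $[M^n]$ is taken with coefficients in $\Z_2$ or, if $M^n$ is orientable, in either $\Z$ or $\Z_2$.

\begin{definition*}
A closed manifold $M^n$ is \emph{essential} if the classifying map $M^n\to K(\pi_1(M^n),1)$ sends $[M^n]$ to a non-zero homology class.
\end{definition*}

This is the definition from [G]. (A homotopical variant is used in [AN]. The two agree for orientable manifolds, see [B].) Let $c(n)$ be the least number such that $\sys_1\le c(n)\vol^{1/n}$ for all essential Riemannian $n$-manifolds. Gromov proved that $c(n)$ is finite and conjectured that it is attained by the round $\R P^n$. Nabutovsky ([N]), building on work of Papasoglu ([P]), proved that $c(n)\le n$. Avvakumov and Nabutovsky stated the weaker conjecture $c(n)=O(\sqrt n)$ ([AN], Conjecture 1.3) and proved an extrinsic analogue of it for submanifolds of $\R^N$.

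\begin{theorem}\label{ess}
Every essential closed Riemannian manifold $M^n$ satisfies
$$\sys_1(M^n)\ \le\ \Big(\sqrt{\frac{\pi n}{2e}}+3\Big)\vol(M^n)^{\frac1n}.$$
\end{theorem}

By Stirling's formula
\begin{equation}\label{stirling}
|S^n|=(\sqrt2+o(1))\,(2\pi e/n)^{n/2}.
\end{equation}
Hence the round $\R P^n$ has $\sys_1/\vol^{1/n}=\sqrt{\pi n/(2e)}+o(1)$, and $c(n)=\sqrt{\pi n/(2e)}+O(1)$. So Gromov's conjectured constant is correct up to a bounded additive error for all essential manifolds, and it is exactly correct for the manifolds in Theorem \ref{pu}. We do not prove the exact inequality for the other essential manifolds.

\subsection{Tame measures}

Let $M^n$ be a closed manifold with a Riemannian metric $g$. Let $\cP(M)$ be the space of Borel probability measures on $M$ with the weak topology. It is compact and metrizable, and $M$ embeds in it by the map $\delta\colon x\mapsto\delta_x$. Put
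$$\sigma=\frac{\vol(M^n)^{1/n}}{\sqrt{2\pi e}}.$$

\begin{definition*}
A \emph{channel} on $M$ is a finite family $p=(p_u)$ of smooth positive functions with $\sum_up_u=1$. Its \emph{Fisher tensor} and its \emph{strength} are
$$J_p=\sum_u\frac{dp_u\otimes dp_u}{p_u},\qquad a(p)=\frac1n\max_M\,\tr_gJ_p.$$
The \emph{mutual information} of $p$ with respect to $\mu\in\cP(M)$ is
$$I_p(\mu)=\int\sum_up_u\log\frac{p_u}{q_u}\,d\mu,\qquad\text{where}\quad q_u=\int p_u\,d\mu .$$
A measure $\mu$ is \emph{tame} if $I_p(\mu)\le\frac n2\log\big(1+\sigma^2a(p)\big)$ for every channel $p$.
\end{definition*}

The function $I_p$ is continuous and non-negative on $\cP(M)$. It vanishes on the Dirac measures, so these are tame.

The model for this definition is the Gaussian measure on $\R^n$ with covariance $s\cdot\mathrm{Id}$. Its entropy is $\frac n2\log(2\pi es)$, which equals $\log\vol(M^n)$ when $s=\sigma^2$. It satisfies $I_p\le\frac n2\log(1+s\,a(p))$ by Efroimovich's inequality ([Ef], see also [ALPC]). We use this fact only as motivation.

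\begin{theorem}\label{tame}
Let $M^n$ be a closed Riemannian manifold, and let $\cU\subset\cP(M)$ be an open set containing all tame measures. Then $\delta_*[M^n]=0$ in $H_n(\cU)$.
\end{theorem}

\subsection{Ideas of the proofs}

In Section 2 we deduce Theorem \ref{ess} from Theorem \ref{tame}. Most of the mass of a tame measure lies in a ball of radius about $\frac\pi2\sigma\sqrt n$. The proof of this fact is a version of the Herbst argument, in the form used to bound diameters by entropy--energy inequalities ([BL]). We apply it to the optimal channels of rate-distortion theory ([CT]). If the systole were noticeably larger than twice this radius, the classifying map of $M^n$ would extend to a neighborhood of the tame measures, which Theorem \ref{tame} forbids. This scheme is Gromov's filling radius argument from [G], with $\cP(M)$ in place of $L^\infty(M)$. Embeddings into spaces of measures are also central to [BCG].

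Theorem \ref{tame} is proved in Section 3. We first replace the points of $M^n$ by small Gaussian measures. This puts $M^n$ inside a finite-dimensional domain of measures that, for some $s$, behave at least as well as a Gaussian of variance $s$ with respect to a weighted family of channels. We then construct an exhaustion function on this domain whose critical points have index less than $n$, as in the argument of Andreotti and Frankel ([AF]). The main step is Lemma \ref{key}, which treats channels of different strengths simultaneously and with no loss. The choice of the domain was suggested by Eldan's stochastic localization ([El]). Finally, we let the weights vary over a sphere, and a fixed point argument turns one inequality for a weighted average into inequalities for all the channels.

In Section 4 we remove the additive error by the tensor power trick, using spherical joins as products. A counterexample to Theorem \ref{pu} in one dimension would give counterexamples by an exponential factor in high dimensions, and these are excluded by Section 2. Theorem \ref{fill} then follows by identifying antipodal boundary points, as in [G].

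\section{Proof of Theorem \ref{ess}}

\subsection{Concentration of tame measures}

We use the standard fact that a $1$-Lipschitz function on $M$ is a uniform limit of smooth $1$-Lipschitz functions.

\begin{lemma}\label{conc}
Let $\mu$ be tame. Then:
\par\noindent
(1) $\Var_\mu f\le\sigma^2$ for every $1$-Lipschitz function $f$;
\par\noindent
(2) there is a point $u\in M$ such that $\int\dist(u,x)\,d\mu(x)\le\frac\pi2\sigma\sqrt n$.
\end{lemma}

\begin{proof}
(1) We may assume that $f$ is smooth and $\int f\,d\mu=0$. For small $\eta$ the channel $p_\pm=\frac12(1\pm\eta f)$ has $n\,a(p)\le\eta^2+O(\eta^4)$ and $I_p(\mu)=\frac12\eta^2\Var_\mu f+O(\eta^4)$. Apply the definition of tameness and let $\eta\to0$.

(2) Fix $\eta>0$ and a finite $\eta$-net $U\subset M$. For each $u\in U$ choose a smooth $1$-Lipschitz function $f_u$ with $|f_u-\dist(u,\cdot)|\le\eta$. For $\lambda>0$ put
$$\Lambda(\lambda)=\min_q\Big(-\frac1\lambda\int\log Z_q\,d\mu\Big),\qquad Z_q=\sum_{u\in U}q_ue^{-\lambda f_u},$$
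where $q$ runs over the probability vectors on $U$. Let $q$ be a minimizer, and define a channel by $p_u=q_ue^{-\lambda f_u}/Z_q$, keeping only those $u$ for which $q_u>0$. By minimality, $\int e^{-\lambda f_u}Z_q^{-1}d\mu$ has the same value for all such $u$. Averaging with the weights $q_u$ shows that this value is $1$. Thus $\int p_u\,d\mu=q_u$, and so
$$\Lambda(\lambda)=\frac{I_p(\mu)}{\lambda}+\int\sum_up_uf_u\,d\mu .$$
For $0<\lambda'<\lambda$, Jensen's inequality gives
$$-\log\sum_uq_ue^{-\lambda'f_u}\le\sum_up_u\Big(\log\frac{p_u}{q_u}+\lambda'f_u\Big).$$
Integrating, we get $\Lambda(\lambda')\le\Lambda(\lambda)+I_p(\mu)(\frac1{\lambda'}-\frac1\lambda)$.

Since $dp_u=-\lambda p_u(df_u-\sum_vp_v\,df_v)$, we have
$$\tr_gJ_p=\lambda^2\Big(\sum_up_u|df_u|^2-\Big|\sum_up_u\,df_u\Big|^2\Big)\le\lambda^2.$$
As $\mu$ is tame, it follows that
$$\Lambda(\lambda')\le\Lambda(\lambda)+\frac n2\log\Big(1+\frac{\sigma^2\lambda^2}{n}\Big)\Big(\frac1{\lambda'}-\frac1\lambda\Big).$$
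Summing over finer and finer partitions of an interval $[\lambda_0,\lambda_1]\subset(0,\infty)$, we obtain
$$\Lambda(\lambda_0)-\Lambda(\lambda_1)\le\frac n2\int_0^\infty\log\Big(1+\frac{\sigma^2\lambda^2}{n}\Big)\frac{d\lambda}{\lambda^2}=\frac\pi2\sigma\sqrt n .$$
The uniform vector $q$ shows that $\Lambda(\lambda_1)\le2\eta+\lambda_1^{-1}\log|U|$. Also, $\Lambda(\lambda_0)\to\min_u\int f_u\,d\mu$ as $\lambda_0\to0$. Therefore some $u\in U$ satisfies $\int\dist(u,x)\,d\mu\le\frac\pi2\sigma\sqrt n+3\eta$. Let $\eta\to0$ and use the compactness of $M$.
\end{proof}

\subsection{Extending a covering to the tame measures}

Theorem \ref{ess} is the case of the universal covering in the next proposition, because $12/\sqrt{2\pi e}<3$.

\begin{proposition}\label{rel}
Let $\tilde M\to M^n$ be a regular covering of a closed Riemannian manifold with deck group $\Gamma$. Assume that its classifying map $M^n\to K(\Gamma,1)$ sends $[M^n]$ to a non-zero class. Let $L$ be the least distance between two distinct points of $\tilde M$ in the same fiber. Then
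$$L\le(\pi\sqrt n+12)\,\sigma .$$
\end{proposition}

\begin{proof}
Suppose not, and put $R=\frac\pi2\sigma\sqrt n+4\sigma$. Then $L>2R+4\sigma$. For $u\in M$ let $B_u$ be the open ball of radius $R$ centered at $u$, and let
$$\cU_u=\Big\{\mu\in\cP(M):\ \mu(B_u)>\tfrac9{10},\quad\sup_f\Var_\mu f<\tfrac{16}{15}\sigma^2\Big\},$$
where $f$ runs over the $1$-Lipschitz functions. These functions form a compact family modulo constants, so the supremum is continuous in $\mu$, and $\cU_u$ is open. By Lemma \ref{conc} and Chebyshev's inequality, $\cU=\bigcup_u\cU_u$ contains all tame measures. Note that $\delta^{-1}(\cU_u)=B_u$.

Choose a lift $\tilde u$ of each $u$. Since $2R<L$, there is a section $\ell_u\colon B_u\to\tilde M$ whose image is the ball of radius $R$ centered at $\tilde u$. Define $\gamma_{uv}\colon B_u\cap B_v\to\Gamma$ by $\ell_u(x)=\gamma_{uv}(x)\ell_v(x)$.

Distinct level sets of $\gamma_{uv}$ are at distance at least $4\sigma$ from each other. Indeed, let $x,x'\in B_u\cap B_v$ and $\dist(x,x')<4\sigma$. Lift a shortest path from $x$ to $x'$, starting at $\ell_u(x)=\gamma_{uv}(x)\ell_v(x)$. The endpoint of the lift is within $2R+4\sigma<L$ of both $\ell_u(x')$ and $\gamma_{uv}(x)\ell_v(x')$, so it equals both. Hence $\gamma_{uv}(x')=\gamma_{uv}(x)$.

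Let $\mu\in\cU_u\cap\cU_v$, so that $\mu(B_u\cap B_v)>\frac45$. We claim that some level set of $\gamma_{uv}$ has measure greater than $\frac23$. Otherwise some union $K$ of level sets has measure between $\frac2{15}$ and $\frac23$, and the union $K'$ of the remaining ones has measure at least $\frac2{15}$. The function $f=\min(\dist(\cdot,K),4\sigma)$ equals $0$ on $K$ and $4\sigma$ on $K'$. So $\Var_\mu f\ge\frac{2}{15}\cdot2\cdot(2\sigma)^2=\frac{16}{15}\sigma^2$, a contradiction.

Let $\hat\gamma_{uv}(\mu)$ be the value of $\gamma_{uv}$ on this level set. The level sets are open, so $\hat\gamma_{uv}$ is locally constant on $\cU_u\cap\cU_v$. Any three sets of measure greater than $\frac23$ have a common point, so the functions $\hat\gamma_{uv}$ inherit the cocycle identity from the functions $\gamma_{uv}$. Thus they define a principal $\Gamma$-bundle over the metrizable space $\cU$. Its pullback under $\delta$ is $\tilde M$, since $\hat\gamma_{uv}(\delta_x)=\gamma_{uv}(x)$. Therefore the classifying map $M\to K(\Gamma,1)$ factors through $\cU$ up to homotopy. By Theorem \ref{tame} it sends $[M]$ to zero, contrary to the assumption.
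\end{proof}

\section{Proof of Theorem \ref{tame}}

\subsection{A finite-dimensional domain of measures}

\subsubsection{Finitely many channels}

Each measure in the compact set $\cP(M)\setminus\cU$ violates the tameness inequality for some non-constant channel, and violation is an open condition. Hence there are a number $s_*>\sigma^2$ and channels $p_j=(p_{j,u})_u$, $j=0,\dots,k$, of strengths $a_j>0$, with the following property. Write $I_j=I_{p_j}$, $J_j=J_{p_j}$, and
$$\rho_j(\mu)=\max\Big\{0,\ I_j(\mu)-\frac n2\log(1+a_js_*)\Big\},\qquad\rho=(\rho_0,\dots,\rho_k).$$
Then
\begin{equation}\label{cover}
\rho(\mu)\ne0\quad\text{for all }\mu\notin\cU .
\end{equation}
Adding channels if necessary, we assume that $k\ge1$. Define $\eps>0$ by
\begin{equation}\label{eps}
\frac n2\log(2\pi es_*)=\log\vol(M)+\eps .
\end{equation}
A point $z\in S^k\subset\R^{k+1}$ determines weights $\alpha_j=z_j^2$ with $\sum_j\alpha_j=1$. We put $\bar a=\sum_j\alpha_ja_j$.

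\subsubsection{Information and entropy}

Let $t>0$ be a small number, to be fixed in Lemma \ref{start}. Partition $M$ into finitely many Borel cells of positive volume and of diameter at most $t$. Mark a point in each cell. Let $Y$ be the set of marked points, and let $v_y$ be the volume of the cell containing $y\in Y$. Let $\Delta\subset\cP(M)$ be the open simplex of probability measures $\mu=\sum_{y\in Y}\mu_y\delta_y$ with all $\mu_y>0$. The entropy
$$H(\mu)=-\sum_y\mu_y\log\frac{\mu_y}{v_y}$$
is concave, and $H(\mu)\le\log\vol(M)$. For $z\in S^k$, $\mu\in\Delta$ and $s>0$ define
\begin{align*}
A&=\sum_j\alpha_jI_j(\mu),& A_0(s)&=\frac n2\sum_j\alpha_j\log(1+a_js),\\
B&=\sum_j\alpha_ja_j\big(H(\mu)-I_j(\mu)\big),& B_0(s)&=\frac n2\sum_j\alpha_ja_j\log\frac{2\pi es}{1+a_js}-\eps\bar a .
\end{align*}
We suppress the dependence on $z$ in the notation. Apart from the term $\eps\bar a$, the functions $A_0$ and $B_0$ are the values of $A$ and $B$ in the Gaussian model. Both are increasing in $s$, since
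\begin{equation}\label{deriv}
A_0'(s)=\frac{nb}{2s},\qquad B_0'(s)=\frac{A_0'(s)}{s},\qquad\text{where}\quad b=\sum_j\alpha_j\frac{a_js}{1+a_js}>0 .
\end{equation}

\subsubsection{Two quadratic forms}

Let $\cV$ be the space of real functions on $Y$ modulo constants. For $\mu\in\Delta$ put $q_{j,u}=\int p_{j,u}\,d\mu$, and consider the probability measures $\mu^{j,u}=p_{j,u}\mu/q_{j,u}$. Define symmetric bilinear forms on $\cV$ by
$$\cT_j(\phi,\psi)=\sum_u\frac{\Cov_\mu(\phi,p_{j,u})\Cov_\mu(\psi,p_{j,u})}{q_{j,u}},\qquad\cE_j(\phi,\psi)=\sum_uq_{j,u}\Cov_{\mu^{j,u}}(\phi,\psi).$$
They are positive semidefinite, and the law of total covariance says that
\begin{equation}\label{total}
\cT_j+\cE_j=\Cov_\mu .
\end{equation}
Put
$$\cT=\sum_j\alpha_j\cT_j,\qquad\cE=\sum_j\alpha_ja_j\cE_j,\qquad Q=s\,\cE-\cT .$$
We abbreviate $\cT(\phi,\phi)$ to $\cT(\phi)$, and similarly for other forms.

\begin{definition*}
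Let $\Omega$ be the open set of all triples $(z,\mu,s)\in S^k\times\Delta\times(t,\infty)$ such that
$$A_0(s)-1<A<A_0(s),\qquad B>B_0(s),\qquad Q\text{ is positive definite on }\cV .$$
\end{definition*}

The volume of $M$ enters the argument through the next lemma.

\begin{lemma}\label{nofix}
If $(z,\mu,s)\in\Omega$ and $\rho(\mu)\ne0$, then $z\ne\rho(\mu)/|\rho(\mu)|$.
\end{lemma}

\begin{proof}
Otherwise $I_j(\mu)>\frac n2\log(1+a_js_*)$ whenever $\alpha_j>0$. Then $A_0(s)>A>A_0(s_*)$, so $s>s_*$. On the other hand, the bound $H(\mu)\le\log\vol(M)$ and \eqref{eps} give $B<B_0(s_*)$. Hence $B<B_0(s)$, which contradicts the definition of $\Omega$.
\end{proof}

\subsection{Small Gaussian measures}

\begin{lemma}\label{start}
If $t$ is sufficiently small, there is a continuous map
$$\iota\colon S^k\times M\to\Omega,\qquad\iota(z,x)=(z,\mu_{z,x},s),$$
such that every segment $[\delta_x,\mu_{z,x}]\subset\cP(M)$ lies in $\cU$.
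\end{lemma}

\begin{proof}
Choose $\eta>0$ with $\eta+n\log(1+\eta)<\eps$, and put $s=(1+\eta)t$. Fix a continuous, compactly supported, rotation invariant probability density $f_0$ on $\R^n$ with covariance $\mathrm{Id}$ and with $-\int f_0\log f_0>\frac n2\log(2\pi e)-\eta$. One can obtain it by cutting off and rescaling the standard Gaussian density. All error terms below are uniform in $z$ and $x$ as $t\to0$.

For $z\in S^k$ consider the Riemannian metric
$$h=\frac1{\bar a}\sum_j\alpha_jJ_j+\eta g .$$
We have $\tr_gh\le n(1+\eta)$, and therefore $\det_gh\le(1+\eta)^n$. Let $\xi$ be a random vector in $T_xM$ that has density $f_0$ in an $h$-orthonormal basis. Let $\nu$ be the law of $\exp_x(\sqrt t\,\xi)$, where $\exp$ is the exponential map of $g$. Move the $\nu$-mass of each cell to its marked point, and call the resulting measure $\nu'$. Define
$$\mu_{z,x}=(1-t^2)\,\nu'+t^2\sum_y\frac{v_y}{\vol(M)}\,\delta_y\ \in\Delta .$$
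This measure depends continuously on $(z,x)$. It tends to $\delta_x$ uniformly as $t\to0$, and $\delta(M)$ is a compact subset of $\cU$. So the assertion about the segments holds for small $t$. It remains to check the inequalities that define $\Omega$.

\emph{Entropy.} The entropy of $\nu$ relative to the Riemannian volume of $g$ is
$$-\int f_0\log f_0+\frac n2\log t-\frac12\log{\det}_gh(x)+o(1).$$
By Jensen's inequality on each cell, $H(\nu')$ is at least as large. By the concavity of $H$,
\begin{equation}\label{ent}
H(\mu_{z,x})\ge\frac n2\log(2\pi es)-\eta-n\log(1+\eta)-o(1).
\end{equation}

\emph{Information.} Let $y$ be a random point with law $\mu_{z,x}$. We couple it with $\xi$ so that, with probability at least $1-t^2$, it lies within distance $t$ of $\exp_x(\sqrt t\,\xi)$. Then
$$p_{j,u}(y)=p_{j,u}(x)+\sqrt t\,dp_{j,u}(\xi)+O(t)$$
in the $L^2$-norm, and $q_{j,u}=p_{j,u}(x)+O(t)$. Let $\Xi$ be the random vector with coordinates
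$$\Xi_{j,u}=\sqrt{\alpha_j/q_{j,u}}\;\big(p_{j,u}(y)-q_{j,u}\big).$$
Then $\Xi=\sqrt t\,P\xi+O(t)$ in $L^2$, where $P$ is a linear map with
$$|P\xi|^2=\sum_j\alpha_jJ_j(\xi,\xi)\le\bar a\,h(\xi,\xi).$$
Hence the covariance matrix of $\Xi$ has norm at most $\bar at+o(t)$ and trace at most $n\bar at+o(t)$.

We have $p\log\frac pq=(p-q)+\frac{(p-q)^2}{2q}+O(|p-q|^3)$, and the third absolute moment of $p_{j,u}(y)-q_{j,u}$ is $O(t^{3/2})$. Therefore every $I_j$ is $O(t)$, and
$$0\le A=\tfrac12\mathbb E|\Xi|^2+o(t)\le\tfrac12n\bar at+o(t).$$
Since $A_0(s)=\frac12n\bar a(1+\eta)t+o(t)$, we get $A_0(s)-1<A<A_0(s)$ for small $t$. Next,
$$B-B_0(s)=\bar a\Big(H(\mu_{z,x})-\frac n2\log(2\pi es)+\eps\Big)+O(t),$$
and this is positive for small $t$ by \eqref{ent} and the choice of $\eta$.

\emph{The form $Q$.} For every $\phi\in\cV$, the Cauchy--Schwarz inequality gives
$$\cT(\phi)=|\Cov(\phi(y),\Xi)|^2\le(\bar at+o(t))\Var\phi .$$
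By \eqref{total},
$$\cE(\phi)\ge\bar a\Var\phi-(\max_ja_j)\cT(\phi)\ge(\bar a-O(t))\Var\phi .$$
Thus $Q(\phi)\ge(\eta\bar at-o(t))\Var\phi$, with an error term independent of $\phi$. So $Q$ is positive definite for small $t$.
\end{proof}

From now on $t$ is fixed.

\subsection{Morse theory on $\Omega$}

The aim of this subsection is to prove the following statement.

\begin{proposition}\label{morse}
$H_{n+k}(\Omega)=0$, with coefficients in $\Z$ or in $\Z_2$.
\end{proposition}

\subsubsection{Second derivatives}

We identify $\cV$ with the tangent space of $\Delta$ at $\mu$ as follows: represent an element of $\cV$ by a function $\psi$ with $\int\psi\,d\mu=0$, and take the vector $\psi\mu$. For a function $f(z,\mu,s)$, we denote by $Df(\psi)$ and $D^2f(\psi)$ the first and second derivatives of $f(z,\mu+r\psi\mu,s)$ in $r$ at $r=0$.

The function $I_j$ differs from $-\sum_uq_{j,u}\log q_{j,u}$ by a linear function of $\mu$, and $Dq_{j,u}(\psi)=\Cov_\mu(\psi,p_{j,u})$. Hence $D^2I_j=-\cT_j$. Also $D^2H=-\Var_\mu$. Together with \eqref{total} this gives
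\begin{equation}\label{hess}
D^2A=-\cT,\qquad D^2B=-\cE .
\end{equation}

\begin{lemma}\label{key}
Fix $\phi\in\cV$, and regard $Q(\phi)$ as a function of $(z,\mu,s)$. Then
$$D^2[Q(\phi)](\psi)\le\frac2b\,\cT(\phi,\psi)^2 .$$
\end{lemma}

\begin{proof}
By \eqref{total},
$$Q(\phi)=\sum_j\alpha_j\big((1+a_js)\cE_j(\phi)-\Var_\mu\phi\big).$$
Put $\beta=\Cov_\mu(\phi,\psi)$. Then $D^2[\Var_\mu\phi](\psi)=-2\beta^2$. Further,
$$\cE_j(\phi)=\int\phi^2d\mu-\sum_u\frac{m_{j,u}^2}{q_{j,u}},\qquad m_{j,u}=\int\phi\,p_{j,u}\,d\mu .$$
If $m$ and $q>0$ are linear functions, then $D^2(m^2/q)=\frac2q(Dm-\frac mqDq)^2$. In our case $Dm-\frac mqDq$ equals $q_{j,u}\Cov_{\mu^{j,u}}(\phi,\psi)$. Therefore, by the Cauchy--Schwarz inequality,
$$D^2[\cE_j(\phi)](\psi)=-2\sum_uq_{j,u}\Cov_{\mu^{j,u}}(\phi,\psi)^2\le-2\,\cE_j(\phi,\psi)^2 .$$
Now we use the relations
$$(1+a_js)\,\cE_j(\phi,\psi)^2\ge2\beta\,\cE_j(\phi,\psi)-\frac{\beta^2}{1+a_js},\qquad\cE_j(\phi,\psi)=\beta-\cT_j(\phi,\psi).$$
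They give
\begin{align*}
\tfrac12D^2[Q(\phi)](\psi)&\le\sum_j\alpha_j\big(\beta^2-(1+a_js)\cE_j(\phi,\psi)^2\big)\\
&\le\sum_j\alpha_j\Big(2\beta\,\cT_j(\phi,\psi)-\frac{a_js}{1+a_js}\,\beta^2\Big)\\
&=2\beta\,\cT(\phi,\psi)-b\beta^2\ \le\ \frac{\cT(\phi,\psi)^2}{b}.\qedhere
\end{align*}
\end{proof}

\subsubsection{A barrier function}

Consider the following positive functions on $\Omega$:
$$f_1=s-t,\qquad f_2=A_0-A,\qquad f_3=A-A_0+1,\qquad f_4=B-B_0 .$$
Computing determinants in a fixed basis of $\cV$, put
$$F=-\sum_{i=1}^4\log f_i-\log\det Q-\sum_{y\in Y}\log\mu_y .$$
This is a smooth function on $\Omega$.

Its sublevel sets are compact. Indeed, $A$ is bounded, so the inequality $f_3>0$ bounds $s$ from above on $\Omega$. The functions $f_i$, $\mu_y$ and the form $Q$ extend continuously to $S^k\times\overline\Delta\times[t,\infty)$. Hence all the arguments of the logarithms are bounded above on $\Omega$, and on a sublevel set of $F$ they are also bounded away from zero. Every limit point of such a set therefore lies in $\Omega$.

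\begin{lemma}\label{index}
At each point of $\Omega$ where $\partial_sF\ge0$, there is a subspace $\cV_0\subset\cV$ of codimension at most $n-1$ such that $D^2F(\psi)\ge|\psi\mu|^2$ for all $\psi\in\cV_0$. Here $|\cdot|$ is the Euclidean norm on $\R^Y$.
\end{lemma}

\begin{proof}
For a function $f$ on $\Omega$ define a quadratic form on $\cV$ by
$$\cL f=D^2f-\frac{\partial_sf}{A_0'(s)}\,\cT .$$
Since $\partial_sF\ge0$, we have $D^2F\ge\cL F$. So it suffices to estimate $\cL F$, and we do this term by term.

If $f>0$, then $\cL(-\log f)=(Df/f)^2-\cL f/f$. By \eqref{deriv} and \eqref{hess},
$$\cL f_1=-\cT/A_0'\le0,\qquad\cL f_2=\cL f_3=0,\qquad\cL f_4=-\cE+\cT/s=-Q/s\le0 .$$
Hence $\cL(-\log f_i)\ge0$ for all $i$. Also,
$$\cL\Big(-\sum_y\log\mu_y\Big)(\psi)=\sum_y\psi(y)^2\ge|\psi\mu|^2.$$

For the remaining term, choose a basis $(\phi_i)$ of $\cV$ that is $Q$-orthonormal at the given point, and keep it fixed while differentiating. A change of basis alters $\log\det Q$ by a constant, so we may compute in this basis. At the given point
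$$D^2(-\log\det Q)=\tr\big((DQ)^2\big)-\sum_iD^2[Q(\phi_i)],\qquad\partial_s(-\log\det Q)=-\sum_i\cE(\phi_i).$$
The matrix $DQ$ is symmetric, so the trace term is non-negative. Lemma \ref{key} and \eqref{deriv} now give
\begin{equation}\label{trace}
\cL(-\log\det Q)(\psi)\ge\frac2b\Big(\frac\kappa n\,\cT(\psi)-\sum_i\cT(\phi_i,\psi)^2\Big),\qquad\kappa=s\sum_i\cE(\phi_i).
\end{equation}

Regard $\cT$ as an inner product on $\cV/\ker\cT$. With respect to it, the non-negative form $\sum_i\cT(\phi_i,\cdot)^2$ has trace $\sum_i\cT(\phi_i)$. This is strictly less than $\kappa$, because $Q(\phi_i)>0$. Therefore at most $n-1$ eigenvalues of this form exceed $\kappa/n$. So the right-hand side of \eqref{trace} is non-negative on a subspace of $\cV$ of codimension at most $n-1$.
\end{proof}

\subsubsection{Proof of Proposition \ref{morse}}

By Sard's theorem, every compact subset of $\Omega$ lies in $\Omega_c=\{F<c\}$ for some regular value $c$ of $F$. So it suffices to show that $H_{n+k}(\Omega_c)=0$ for every regular value $c$. For $0<\eta\le1$ consider the function
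$$\Phi=-s-\eta\log(c-F)$$
on $\Omega_c$. It is proper and bounded below. At a critical point of $\Phi$ we have
$$ds=\lambda\,dF,\qquad\lambda=\frac{\eta}{c-F}>0 .$$
In particular $\partial_sF>0$ there, and Lemma \ref{index} applies.

We measure norms in the product metric of $S^k\times\Delta\times\R$. Since $c$ is a regular value, there is $c_0>0$ such that $|dF|\ge c_0$ on $\{c-c_0\le F\le c\}$. At a critical point in this set $\lambda=1/|dF|\le1/c_0$. At any other critical point $\lambda\le\eta/c_0$. So $\lambda\le1/c_0$ at all critical points, whatever the value of $\eta$. In particular, the critical set of $\Phi$ is compact.

At a critical point, the restriction of the Hessian of $\Phi$ to the $(\mu,s)$-directions equals
$$\lambda F''+\frac{\eta\,dF^2}{(c-F)^2}=\lambda F''+\frac{ds^2}{\eta},$$
where $F''$ is the Hessian of $F$ in the affine coordinates $(\mu,s)$. Let $C$ be a bound for the norm of $F''$ on $\{F\le c\}$. For $\psi\in\cV_0$ and $\dot s\in\R$, the value of $F''$ on the vector $(\psi\mu,\dot s)$ is at least
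$$|\psi\mu|^2-2C|\psi\mu||\dot s|-C\dot s^2\ \ge\ \tfrac12|\psi\mu|^2-(2C^2+C)\dot s^2 .$$
Fix $\eta$ so that $1/\eta>(2C^2+C)/c_0$. Then at each critical point the Hessian of $\Phi$ is positive definite on $\cV_0\oplus\R$. This subspace has codimension at most $k+n-1$ in the tangent space of $\Omega$.

The existence of a positive subspace of this codimension persists on a neighborhood of the critical set and under $C^2$-small perturbations. So a sufficiently small perturbation of $\Phi$ is a proper Morse function on $\Omega_c$, bounded below, all of whose critical points have index at most $n+k-1$. Hence $\Omega_c$ is homotopy equivalent to a CW complex of dimension at most $n+k-1$ ([M], Theorem 3.5). \qed

\subsection{Proof of Theorem \ref{tame}}

Let $\Omega'$ be the subset of $\Omega$ where $\mu\in\cU$, and let $\Omega''$ be the subset where $\rho(\mu)\ne0$. Both sets are open, and by \eqref{cover} they cover $\Omega$. The map $\iota$ of Lemma \ref{start} takes values in $\Omega'$. Put
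$$\zeta=\iota_*[S^k\times M]\in H_{n+k}(\Omega').$$
By excision, $H_{n+k}(\Omega',\Omega'\cap\Omega'')\cong H_{n+k}(\Omega,\Omega'')$. The map from $H_{n+k}(\Omega')$ to this group factors through $H_{n+k}(\Omega)$, which vanishes by Proposition \ref{morse}. So the image $\bar\zeta$ of $\zeta$ in $H_{n+k}(\Omega',\Omega'\cap\Omega'')$ is zero.

Consider the projection $z\colon\Omega\to S^k$, and let $\omega$ be a generator of $H^k(S^k)$. By Lemma \ref{nofix}, on $\Omega''$ the segment from $z$ to $-\rho/|\rho|$ never passes through the origin. So $z|_{\Omega''}$ is homotopic to $-\rho/|\rho|$. The latter map has non-positive coordinates. It is therefore not surjective, and hence null-homotopic. It follows that $z^*\omega$ is the image of a class $\bar\omega\in H^k(\Omega,\Omega'')$.

Restrict $\bar\omega$ to the pair $(\Omega',\Omega'\cap\Omega'')$. By the naturality of the cap product,
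$$\pm\,\iota_*[\{\mathrm{pt}\}\times M]=z^*\omega\frown\zeta=\bar\omega\frown\bar\zeta=0\quad\text{in }H_n(\Omega').$$
Now apply the projection $\Omega'\to\cU$, $(z,\mu,s)\mapsto\mu$. By Lemma \ref{start}, the map $x\mapsto\mu_{z,x}$ is homotopic to $\delta$ in $\cU$. Thus $\delta_*[M]=0$ in $H_n(\cU)$. \qed

\section{Proofs of Theorems \ref{pu} and \ref{fill}}

\subsection{Spherical joins and proof of Theorem \ref{pu}}

Rescale the metric so that $\sys_w(M)=\pi$. Let $X\to M$ be the double covering defined by $w$, and let $\tau$ be its deck transformation. Then $\dist_X(x,\tau x)\ge\pi$ for all $x$. Put $\theta=\vol(X)/|S^n|$. We must show that $\theta\ge1$.

We use a smooth model of the join of $m\ge2$ copies of $X$. Let the $i$th generator of $\Z_2^m$ act on $X^m\times S^{m-1}$ by $(x_i,r_i)\mapsto(\tau x_i,-r_i)$, leaving the other coordinates unchanged. This action is free. The quotient $X_m$ is a closed manifold of dimension $N=m(n+1)-1$. The map $\tau_m(x,r)=(x,-r)$ induces a free involution of $X_m$, and we put $M_m=X_m/\tau_m$. For $\eta>0$ the Riemannian metric
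$$g_\eta=g_{S^{m-1}}+\sum_{i=1}^m(r_i^2+\eta)\,g_i,$$
where $g_i$ is the metric of the $i$th copy of $X$, descends to $X_m$ and to $M_m$.

\begin{lemma}\label{join}
(1) The classifying map of the double covering $X_m\to M_m$ sends $[M_m]$ to the non-zero element of $H_N(\R P^\infty;\Z_2)$.
\par\noindent
(2) $\vol(X_m,g_\eta)\to\theta^m|S^N|$ as $\eta\to0$.
\par\noindent
(3) The involution $\tau_m$ moves every point of $(X_m,g_\eta)$ by a distance of at least $\pi$.
\end{lemma}

\begin{proof}
Let $S_+\subset S^{m-1}$ be the set where all $r_i>0$. The subset of $X_m$ where all $r_i\ne0$ has full measure and is identified with $X^m\times S_+$. In the same way, the subset of $S^N\subset(\R^{n+1})^m$ where all $m$ components are non-zero is identified with $(S^n)^m\times S_+$.

(1) By cellular approximation, $w$ is induced by a smooth map $M\to\R P^n$. This map has degree one modulo $2$, since $w^n\ne0$. It lifts to a map $G\colon X\to S^n$ of degree one modulo $2$ with $G\circ\tau=-G$. The formula
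$$(x,r)\mapsto\big(r_1G(x_1),\dots,r_mG(x_m)\big)$$
defines a map $X_m\to S^N$ that takes $\tau_m$ to the antipodal involution. Over $(S^n)^m\times S_+$ it equals $G\times\dots\times G\times\mathrm{id}$. So it has degree one modulo $2$, and the same holds for the induced map $M_m\to\R P^N$.

(2) The limit equals $\vol(X)^m\int_{S_+}\prod_ir_i^n$. The same computation for the unit sphere gives $|S^N|=|S^n|^m\int_{S_+}\prod_ir_i^n$.

(3) Fix a point $(x^0,r^0)$. On $X$ define
$$f_i=\tfrac12\min\{\dist(\cdot,\tau x_i^0),\pi\}-\tfrac12\min\{\dist(\cdot,x_i^0),\pi\}.$$
This function is $1$-Lipschitz, $f_i\circ\tau=-f_i$, and $f_i(x_i^0)=\pi/2$. Hence
$$\Psi(x,r)=\sum_ir_i^0\,r_i\sin f_i(x_i)$$
is a well defined Lipschitz function on $X_m$. It equals $1$ at $(x^0,r^0)$ and $-1$ at $(x^0,-r^0)$.

The squared norm of its gradient along $S^{m-1}$ is $\sum_i(r_i^0)^2\sin^2f_i-\Psi^2$. So along any unit speed curve we have, almost everywhere,
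$$\dot\Psi^2\le\sum_i(r_i^0)^2\sin^2f_i-\Psi^2+\sum_i\frac{r_i^2}{r_i^2+\eta}(r_i^0)^2\cos^2f_i\le1-\Psi^2 .$$
A curve along which $\Psi$ passes from $1$ to $-1$ therefore has length at least $\int_{-1}^1(1-y^2)^{-1/2}dy=\pi$.
\end{proof}

Apply Proposition \ref{rel} to the covering $X_m\to M_m$, and let $\eta\to0$. By Lemma \ref{join},
$$\pi\le\frac{\pi\sqrt N+12}{\sqrt{2\pi e}}\Big(\frac{\theta^m|S^N|}{2}\Big)^{\frac1N}.$$
By \eqref{stirling}, the right-hand side tends to $\pi\theta^{1/(n+1)}$ as $m\to\infty$. Hence $\theta\ge1$. \qed

\subsection{Proof of Theorem \ref{fill}}

Identify every point $x\in\partial W=S^{n-1}$ with $-x$. A collar of $\partial W$ makes the quotient $M$ a closed smooth manifold. The image of $\partial W$ is a one-sided hypersurface $\Sigma\cong\R P^{n-1}$. Let $w\in H^1(M;\Z_2)$ be the class Poincar\'e dual to $\Sigma$. The corresponding double covering $X$ consists of two copies of $W$, glued along their boundaries by the antipodal map. Over $\Sigma$ it is the covering $S^{n-1}\to\R P^{n-1}$. Therefore
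$$\langle w^n,[M]\rangle=\langle w^{n-1},[\Sigma]\rangle=1 .$$

The metric $g$ of $W$ need not extend smoothly across $\Sigma$, so we enlarge it slightly. Choose a smooth metric $g_1$ on $M$ whose pullback to $W$ is at least $g$. Let $\chi\colon M\to[0,1]$ be a smooth function that equals $1$ near $\Sigma$ and is supported in a thin neighborhood of $\Sigma$. Then $g'=(1-\chi)g+\chi g_1$ is a smooth metric on $M$, and $g'\ge g$. Given $\eta>0$, we can choose the neighborhood so thin that $\vol(M,g')\le\vol(W,g)+\eta$.

Consider a loop in $M$ on which $w$ does not vanish. After an arbitrarily small change of length, we may assume that it is smooth and transverse to $\Sigma$. It meets $\Sigma$, so it lifts to a path in $X$ from a point $x$ of the common boundary $S^{n-1}$ to $-x$. This path consists of finitely many arcs, each lying in one copy of $W$ and having its endpoints on $S^{n-1}$. By the hypothesis on $W$, the length of each arc is at least the spherical distance between its endpoints. So the whole path has length at least $\pi$.

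Thus $\sys_w(M,g')\ge\pi$, and Theorem \ref{pu} gives $\vol(W,g)+\eta\ge\frac12|S^n|$. Let $\eta\to0$. \qed

\end{document}
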